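\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\E}{\mathbf E}
\newcommand{\Oo}{\mathbf O}
\newcommand{\ov}{\overline}

\begin{document}

\title{The sharp form of Huppert's rho-sigma conjecture}
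\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho(G)$ be the set of primes dividing some irreducible character degree of the finite group $G$, and let $\sigma(G)$ be the largest number of primes dividing a single degree. Akhlaghi, Dolfi and Pacifici proved that $|\rho(G)|\le\max\{2\sigma(G)+1,\,3\sigma(G)-4\}$ when the Fitting subgroup of $G$ is trivial. We prove this inequality for every finite group. We also show that the bound $2\sigma(G)+1$ proposed by Manz and Wolf holds unless $G$ involves $\PSL_2(p)$ for at least four primes $p\ge5$. Finally we prove, without any unproved hypothesis on primes, that the coefficient $3$ cannot be lowered even asymptotically.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem on the irreducible character degrees of a finite group $G$ is to decide how thinly their prime divisors can be spread. Writing $\pi(n)$ for the set of prime divisors of $n$, put
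\[
\rho(G)=\bigcup_{\chi\in\Irr(G)}\pi(\chi(1)),\qquad
\sigma(G)=\max_{\chi\in\Irr(G)}|\pi(\chi(1))| .
\]
Huppert's \emph{$\rho$-$\sigma$ conjecture} is the inequality $|\rho(G)|\le3\sigma(G)$, with $2$ in place of $3$ for solvable groups.

For solvable groups, O. Manz and T.R. Wolf \cite{MW} obtained the bound $3\sigma(G)+2$; they also asked whether $2\sigma(G)+1$ is a bound for all finite groups. Simple groups were treated by D.L. Alvis and M. Barry \cite{AB}, and H. Tong-Viet \cite{TV} answered the question of Manz and Wolf positively for almost-simple groups and for $\sigma(G)\le2$. For arbitrary groups, C. Casolo and S. Dolfi \cite{CD} proved $|\rho(G)|\le7\sigma(G)$. This was later improved (see \cite{LY}), but the published general bounds known to us all have a coefficient larger than $3$.

The closest result to ours is due to Z. Akhlaghi, S. Dolfi and E. Pacifici \cite{ADP}. They proved the bound $\max\{2\sigma(G)+1,3\sigma(G)-4\}$ for groups with trivial Fitting subgroup, and the bound $3\sigma(G)$ for groups in which the centralizer of the layer is solvable. Our main result removes the hypothesis from their first theorem.

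\begin{ThmA}
Let $G$ be any finite group.
\begin{enumerate}[\upshape(a)]
\item If $\sigma(G)\le5$, then $|\rho(G)|\le2\sigma(G)+1$.
\item If $\sigma(G)\ge6$, then $|\rho(G)|\le3\sigma(G)-4$.
\end{enumerate}
\end{ThmA}

In particular $|\rho(G)|\le 3\sigma(G)$, and this inequality is strict whenever $\sigma(G)\ge2$. Theorem~A also strengthens the main result of \cite{ADPS}, where the same bounds are obtained with $\sigma(G)$ replaced by the clique number of the character degree graph, which is at least $\sigma(G)$.

The proof shows what is responsible for any failure of the Manz--Wolf inequality. Let $\nu(G)$ be the number of primes $p\ge5$ such that $\PSL_2(p)$ is a section of $G$.

\begin{ThmB}
Every finite group $G$ satisfies $|\rho(G)|\le2\sigma(G)+\max\{1,\nu(G)-2\}$.
\end{ThmB}

It is conjectured in \cite{ADP} that $|\rho(G)|/\sigma(G)$ comes arbitrarily close to $3$ along a sequence of groups with trivial Fitting subgroup; the sequence proposed there depends on a form of the Hardy--Littlewood conjecture. Our last result is unconditional.

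\begin{ThmC}
There is a constant $\delta>0$ such that, for every sufficiently large integer $s$, some direct product $G$ of non-abelian simple groups has $\sigma(G)\le s$ and $|\rho(G)|\ge3s-s^{1-\delta}$.
\end{ThmC}

\begin{example}
If $a,b$ are odd primes and $b$ divides $a-1$, an extraspecial group of order $a^3$ and exponent $a$ has an extension by a group of order $b$ whose degrees are $1,a,b$. Multiplying $A_5$ by $s-1$ such groups, involving pairwise distinct primes larger than $5$, we get $\sigma(G)=s$ and $|\rho(G)|=2s+1$. So Theorem~A(a) is attained for $1\le\sigma(G)\le5$.

The bound in (b) is attained by the groups in \cite[Example~1.1]{ADP}, for instance by the direct product of the groups $\PSL_2(p)$ with $p\in\{29,67,157,227\}$. We do not prove that it is attained for \emph{every} value of $\sigma(G)$. By Remark~\ref{equality}, that would require infinitely many simple groups whose order has at most five prime divisors, and to our knowledge their existence is an open problem.
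\end{example}

Theorems A and B are proved by repeatedly passing to an inertia group. Each step gains the primes dividing the index and may lose some others, and the point is to lose no more primes than are gained. The main tool is an orbit theorem for arbitrary irreducible modules, Proposition~\ref{orbit}. Losing one fixed prime $q$ at every vector is an instance of the condition $\mathcal N_q$ studied in \cite{C,ACDPS}, and our case division for minimal normal subgroups follows \cite[Section~4]{ACDPS}. Colouring the factors of a non-abelian chief factor, and splitting off simple normal subgroups, are ideas from \cite{CD,ADP}.

All groups below are finite. Several of the results we quote depend on the classification of finite simple groups.

\section{Preliminaries}

We use Clifford theory and coprime action freely (see \cite{Is}), together with the Ito--Michler theorem: $q\notin\rho(G)$ if and only if $G$ has a normal abelian Sylow $q$-subgroup. For $N\trianglelefteq G$ we have
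\[
\rho(N)\cup\rho(G/N)\subseteq\rho(G)\subseteq\rho(N)\cup\pi(G/N).
\]
Recall that the Suzuki groups are the only non-abelian simple groups of order prime to $3$.

It is convenient to merge the primes $2$ and $3$. Let $\pi^*(n)$ be the set of odd prime divisors of $n$, with $3$ added if $n$ is even. Then $|\pi^*(n)|\le|\pi(n)|$ and $\pi^*(mn)=\pi^*(m)\cup\pi^*(n)$.

A \emph{reduction} of $G$ is a pair $(X,e)$, with $X$ a section of $G$ and $e$ a positive integer, such that for every $\psi\in\Irr(X)$ the number $e\psi(1)$ divides some irreducible character degree of $G$. An odd prime $q\in\rho(G)$ is \emph{gained} by $(X,e)$ if $q\in\pi^*(e)$, and \emph{lost} if $q\notin\pi^*(e)\cup\rho(X)$. A reduction of a factor group of $G$ is a reduction of $G$. Reductions can be composed: if $(X',e')$ is a reduction of $X$, then $(X',ee')$ is one of $G$. Clifford theory gives two basic examples.

\begin{enumerate}[(R1)]
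\item If $N,C\trianglelefteq G$, $N\cap C=1$ and $\theta\in\Irr(N)$, then $(C,e_\theta)$ is a reduction, where $e_\theta=\theta(1)|G:I_G(\theta)|$.
\item If $G=M\rtimes H$ with $M$ abelian, and $H_v$ is the stabilizer of $v\in\Irr(M)$, then $(H_v,|H:H_v|)$ is a reduction.
\end{enumerate}

We call an odd prime $q$ \emph{affine} for $H$ if a Sylow $q$-subgroup $Q$ of $H$ is abelian and its normal closure is $Y\rtimes Q$, where $Y=Y_q$ is a non-trivial cyclic $q'$-group. In that case $Y\trianglelefteq H$ and $Y=[Y,Q]$. Hence $\C_Y(Q)=1$, the order of $Y$ is odd, and $H=Y\rtimes\N_H(Q)$ by the Frattini argument.

\begin{lemma}\label{affine}
Every group $H$ has a reduction $(X,e)$ such that $\rho(H)\subseteq\pi(e)\cup\rho(X)$ and all the affine primes for $H$ divide $e$. Given one affine prime $q$, we can also require that $|H:\C_H(Y_q)|$ divides $e$.
\end{lemma}

\begin{proof}
If there are no affine primes, take $(H,1)$. Otherwise let $q,Q,Y$ be as above. Then $K=\C_H(Y)=Y\times K_0$, where $K_0=\N_K(Q)$. A faithful $\xi\in\Irr(Y)$ has inertia group $K$, so $(\xi\times\psi)^H$ is irreducible for all $\psi\in\Irr(K_0)$. As $K$ and $K_0$ have the same degrees, $(K,|H:K|)$ is a reduction, and $q$ divides $|H:K|$. An affine prime for $H$ not dividing $|H:K|$ is affine for $K$, so we conclude by induction.
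\end{proof}

As in \cite{ADP}, the \emph{associated prime} of a simple group of Lie type is its characteristic (one is chosen if there are two), and that of $J_1$ is $11$. The other simple groups have none. The following is contained in \cite[Proposition~2.3]{ADP}.

\begin{proposition}\label{simple}
Let $A$ be almost-simple with socle $S$. There are $\theta_1,\theta_2\in\Irr(S)$ such that every prime in $\pi(A)\setminus\pi(S)$ divides $|A:I_A(\theta_1)|$, and every prime in $\pi(S)$, except possibly the associated prime, divides $\theta_1(1)\theta_2(1)$.
\end{proposition}

We close this section with a result on permutation groups. A \emph{colouring} of a set is a map from it to $\{1,2,3,4\}$.

\begin{lemma}\label{colour}
Let $X$ be a transitive permutation group on $\Omega$, with $n=|\Omega|\ge2$. There is a probability distribution on the non-constant colourings $f$ of $\Omega$ such that each prime $q\ge5$ dividing $|X|$ divides $|X:X_f|$ with probability at least $1/2$.
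\end{lemma}

\begin{proof}
Suppose first that $X$ is primitive. Unless $n\ge5$ and $X\ge A_n$, some colouring has trivial stabilizer \cite[Theorem~1 and Lemma~1]{D}. In the remaining case put $h=\lfloor n/2\rfloor$ and $h'=n-h$. Choose $a\in\{1,\dots,h-1\}$ and $a'\in\{1,\dots,h'-1\}$ uniformly and independently, and use colour classes of sizes $a,h-a,a',h'-a'$. Up to a factor $2$, the index $|X:X_f|$ is $\binom nh\binom ha\binom{h'}{a'}$.

Let $5\le q\le n$. We may assume $q\nmid\binom nh$. Write $h=kq+u$ and $h'=k'q+u'$ with $0\le u,u'<q$; by Kummer's theorem $u+u'<q$. The same theorem shows that the probability of $q\nmid\binom ha$ is at most
\[
\frac{(k+1)(u+1)-2}{kq+u-1},
\]
and similarly for $h'$. If $u'=0$, the bound for $h'$ is less than $1/2$. Otherwise $k=k'\ge1$ and $u,u'\le(q-1)/2$. Both bounds are then at most $2/3$, and their product is less than $1/2$.

Now let $X$ be imprimitive, let $\Sigma$ be a minimal non-trivial block, and let $K$ be the kernel of the action on the block system. By induction, choose random colourings $f_0$ of the block system and $f_1$ of $\Sigma$, for the groups induced on these sets. Extend $f_1$ to a colouring $f$ of $\Omega$ in such a way that two blocks have the same vector of colour multiplicities exactly when they have the same $f_0$-colour. This is possible since there are at least ten such vectors. Then $X_f$ stabilizes $f_0$, which settles the primes dividing $|X/K|$. For any other prime $q$ dividing $|X|$, a Sylow $q$-subgroup of $X$ lies in $K$ and induces on $\Sigma$ a non-trivial Sylow subgroup of the group induced by $X_\Sigma$. If it stabilizes $f$, then it stabilizes $f_1$. The result follows.
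\end{proof}

\section{Orbits in irreducible modules}

In this section $V$ is an irreducible $H$-module over the field of prime order $r$. For $0\ne v\in V$ we write $n_v=|H:H_v|$. An odd prime $q\in\rho(H)$ is \emph{lost at $v$} if $q\notin\pi^*(n_v)\cup\rho(H_v)$. This means that $H$ has an abelian Sylow $q$-subgroup $Q$ which is a normal subgroup of $H_v$ but not of $H$, and that $n_v$ is odd if $q=3$. Whenever $q$ is lost at $v$, the letter $Q$ denotes this subgroup. We often use that a normal subgroup of $H$ acting non-trivially on $V$ fixes no non-zero vector.

\begin{lemma}\label{lift}
Let $q$ be lost at $v$, and put $C=\C_H(V)$ and $\ov H=H/C$.
\begin{enumerate}[\upshape(a)]
\item $\Oo_q(\ov H)=1$, and $q$ is lost at $v$ also for $\ov H$.
\item If $q$ is affine for $\ov H$, then it is affine for $H$.
\item If $q$ is affine for $H$, then $Y_q\cap C=1$.
\end{enumerate}
\end{lemma}

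\begin{proof}
Since $C$ normalizes $Q$, the group $Q_0=Q\cap C$ is a normal Sylow subgroup of $C$. So $Q_0\trianglelefteq H$ and $\ov Q\ne1$. As $\Oo_q(\ov H)\le\ov Q$ fixes $v$, we get (a). Part (c) follows from $Y_q\cap\N_H(Q)=1$.

For (b), let $K$ be the normal closure of $Q$. It centralizes $Q_0$ and $C/Q_0$. Hence $K\cap C=Q_0\times C_1$ for a $q'$-group $C_1$, and $K\cap C\le\Z(K)$. The preimage in $K$ of the cyclic normal $q$-complement of $\ov K$ is therefore abelian, so $K=Y\rtimes Q$ with $Y$ an abelian $q'$-group. Now $Y=[Y,Q]$, whence $Y\cap C\le\C_Y(Q)=1$ and $Y$ is cyclic.
\end{proof}

We begin with quasi-simple groups.

\begin{lemma}\label{quasi}
Let the quasi-simple group $S$ act faithfully and irreducibly on the $\mathbb F_r$-space $W$, and let $\pi$ be a set of primes larger than $3$ dividing $|S|$. There is $0\ne w\in W$ with the following properties, where $n_w=|S:S_w|$.
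\begin{enumerate}[\upshape(a)]
\item Let $q\notin\pi(S)\cup\pi^*(n_w)$ be a prime. If a $q$-element of $\N_{\GL(W)}(S)$ fixes $w$ and centralizes $S_w$, then it centralizes $S$.
\item Either at most $|\pi\cap\pi(n_w)|$ primes of $\pi$ are lost at $w$; or $r\in\pi$, no prime other than $r$ is lost at $w$, and $3$ divides $|S|$.
\item If $r\nmid|S|$, then $3$ is not lost at $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=S/\Z(S)$, so that $\pi(T)=\pi(S)$. In this proof the Tits group counts as sporadic, and $A_6$, $\PSU_3(3)$, $\PSL_2(8)$ have only the characteristics $3$, $3$, $2$ respectively. If $T$ has a non-trivial automorphism of order prime to $|T|$, then $T$ is of Lie type and this automorphism is conjugate to a field automorphism. In particular it centralizes no Sylow subgroup for the defining characteristic.

\smallskip
\emph{Case 1: $T$ is of Lie type in characteristic $r$.} Take $w$ fixed by a Sylow $r$-subgroup of $S$. Then (a) holds and (c) is vacuous. A Sylow $r$-subgroup $U$ of $T$ normalizes no non-trivial $q$-subgroup $Q$ with $q\ne r$. Indeed, $UQ$ would lie in a proper parabolic subgroup $P$, and $Q$ would centralize $\Oo_r(P)=\F^*(P)$ (see \cite[2.6.5, 2.6.7]{GLS}). So only $r$ can be lost at $w$, and (b) follows.

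\smallskip
\emph{Case 2: we are not in Case 1, and $|\Aut(T)|$ has a prime divisor $\ge5$ not dividing $|T|$.} Then $T$ is of Lie type, of untwisted rank $l$ say, over a field of order $q_0=p^f$, where $p\ne r$ and $f$ has a prime divisor $\ge5$. So $q_0=32$ or $q_0\ge128$, the latter if $T$ is a Suzuki group, and $|\Aut(T)|\le q_0^{4l^2}$.

Let $\mathbb F=\operatorname{End}_S(W)$ and $d=\dim_{\mathbb F}W$. The bounds of \cite{LS} give $d\ge(q_0-1)\sqrt{q_0/2}$ for the Suzuki groups, $d\ge31$ for $\PSL_2(32)$, and $d\ge(q_0^l-1)/2$ in the other cases. Put $m=3l-1$. Using $r\ge3$ for $\PSL_2(32)$, we get in all cases
\[
d\ge m(1+4l^2\log_rq_0).
\]
Hence $N=\N_{\GL(W)}(S)$ has order at most $|\mathbb F|\,|\Aut(T)|\le|W|^{1/m}$.

By \cite[Sections 3--5]{GS}, any element of odd prime order in $\Aut(T)$ has $m$ conjugates under $T$ which generate a group containing $T$. (For our fields the bounds given there are $2$ for $\PSL_2(q_0)$, the natural dimension for the other classical groups, and $l+3$ for the exceptional groups.) So, if $x\in N$ has odd order and does not centralize $S$, then $m$ suitable conjugates of $\C_W(x)$ intersect trivially, and $|\C_W(x)|\le|W|^{1-1/m}$. Thus some $w$ is fixed by no such $x$. For this $w$, part (a) holds and no prime is lost.

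\smallskip
\emph{Case 3: all the remaining groups.} Here (a) holds for every $w$. In fact a counterexample would have $q=3$ and $T$ a Suzuki group; but then $n_w$ is odd, and $S_w$ contains a Sylow $2$-subgroup. If $S$ has a regular orbit on $W$, we take $w$ in it. So assume there is none.

If $r\nmid|S|$, the theorem of Goodwin and K\"ohler--Pahlings (\cite{KP}; see \cite[Theorem~4.1]{HP}) shows that $T$ is alternating or one of
\[
\PSL_2(7),\ \PSU_3(3),\ \PSU_4(2),\ \PSU_4(3),\ \PSU_5(2),\ \PSp_6(2),\ \mathrm P\Omega_8^+(2),\ J_2 .
\]
Among these, only $A_5,\dots,A_8$ and $\PSL_2(7)$ have abelian Sylow $3$-subgroups, and they have an even number of them. Thus (c) holds for every $w$, and it remains to achieve (b).

If $S=J_4$, a subgroup of index at most $2$ in an elementary abelian subgroup of order $2^{11}$ fixes some $w\ne0$. No non-trivial abelian Sylow subgroup of $J_4$ has a normalizer of order divisible by $2^{10}$ \cite{At}, so no prime is lost at $w$.

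For $S\neq J_4$, we claim that $T$ has no abelian Hall $\{q,q'\}$-subgroup with $5\le q<q'$ in $\pi(T)$. For sporadic groups see \cite{At}, or the list of Hall subgroups of odd order in \cite{G1}. In $A_n$, the centralizer of a Sylow $q$-subgroup has no prime divisor larger than $q$. If $T$ is of Lie type, then by \cite[Corollary~1.2]{Lee} the absence of a regular orbit forces $T$ to be one of
\begin{gather*}
\PSL_2(k)\ \ (k=4,7,8,9,11,13,17,23,25,31),\quad \PSL_3(3),\ \PSL_3(4),\ \PSL_4(2),\ \PSL_4(3),\\
\PSU_3(k)\ \ (k=3,4,5),\quad \PSU_4(2),\ \PSU_4(3),\ \PSU_5(2),\ \PSU_6(2),\\
\PSp_4(7),\ \PSp_6(2),\ \PSp_6(3),\ \mathrm P\Omega_8^+(2),\ {}^2B_2(8),\ G_2(3),\ G_2(4).
\end{gather*}
None of these has an element of order $qq'$. The claim follows.

Suppose that (b) fails for every $w\neq0$. By the claim, exactly one prime $q_w\in\pi$ is lost at $w$, and so $n_w$ is a $\pi'$-number. If $q=q_w$ and $q'=q_{w'}$ were distinct, then $S$ would have a Hall $\{q,q'\}$-subgroup with normal Sylow $q$-subgroup and another with normal Sylow $q'$-subgroup. Hall subgroups for a set of odd primes are conjugate \cite{G2}, so these would be abelian, against the claim. Hence $q=q_w$ does not depend on $w$.

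The subspaces $\C_W(Q)$, for $Q\in\operatorname{Syl}_q(S)$, now partition $W$ and are permuted transitively by $S$. Their cosets are the lines of a linear space on which $W\rtimes S$ is flag-transitive. Flag-transitive groups of affine type, other than subgroups of one-dimensional affine semilinear groups, are classified in \cite{L2}; for lines of size $2$ this is Hering's theorem \cite[Appendix~1]{L1}. When the point stabilizer $S$ is quasi-simple, the classification says that $T$ is of Lie type in characteristic $r$, or $(T,|W|)$ is one of
\begin{gather*}
(A_5,3^4),\quad (A_5,r^2)\text{ with }r\in\{11,19,29,59\},\\
(A_6,2^4),\quad (A_7,2^4),\quad (\PSU_3(3),2^6),\quad (\PSL_2(13),3^6).
\end{gather*}
For $q\ge5$, the number of Sylow $q$-subgroups is $6$ in $A_5$, $36$ in $A_6$, $126$ or $120$ in $A_7$, $288$ in $\PSU_3(3)$, and $78$ or $14$ in $\PSL_2(13)$. In no case does it have the form $(|W|-1)/(r^b-1)$ required by the partition. This contradiction completes the proof.
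\end{proof}

Next we deal with the Fitting subgroup.

\begin{lemma}\label{fitting}
Assume that $H$ is faithful on $V$. There is $L\le\F(H)$ with $\C_V(L)\ne0$ and the following property: if $q$ is lost at a non-zero $v\in\C_V(L)$ and $Q$ centralizes the layer $\E(H)$, then $q$ is affine for $H$.
\end{lemma}

\begin{proof}
Write $F=\F(H)$. Call $L\le F$ \emph{extremal} if it is maximal among the subgroups of $F$ with $\C_V(L)\ne0$. Then $F_v=L$ for all non-zero $v\in\C_V(L)$, so $\N_F(L)/L$ acts fixed-point freely on $\C_V(L)$. Let $\Delta$ be the set of primes $q$ such that, for some extremal $L$, the prime $q$ is lost at a non-zero $v\in\C_V(L)$ and $Q$ centralizes $\E(H)$. In steps (i)--(iii) we fix such $q,L,v$.

Both $L$ and $Q$ are normal in $H_v$, and $\Oo_q(H)=1$; so $[L,Q]=1$. Let $T=\Oo_t(H)$ be a Sylow subgroup of $F$ not centralized by $Q$. Put $L_t=L\cap T$, $N=\N_T(L_t)$ and $Z=\Omega_1(\Z(T))$.

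\smallskip
\noindent\textbf{(i)} \emph{The prime $t$ is odd and $\C_T(Q)=L_t$. All the $Q$-composition factors of $N/L_t$ afford one character $\alpha:Q\to\mathbb F_t^\times$, whose kernel is $\C_Q(T)$. Moreover, $H/\C_H(T)$ has a normal $q$-complement.}

An element of $Q$ centralizing $N/L_t$ centralizes $N$. As $\C_T(N)\le N$, it centralizes $T$ by Thompson's $A\times B$ lemma. The group $N/L_t$ is cyclic or generalized quaternion. So $t=2$ would force $q=3$; but then $n_v$ is odd and $T$ fixes $v$, which is impossible. Thus $t$ is odd and $N/L_t$ is cyclic, which gives $\alpha$. Since $\C_N(Q)=L_t$, the group $L_t$ is self-normalizing in $\C_T(Q)$, and hence equal to it.

We have $Z\le N$, and $Z\not\le L$ because $Z\trianglelefteq H$. So the determinant of the action of $H$ on $Z$ restricts to $\alpha$ on $Q$. The last assertion follows.

\smallskip
\noindent\textbf{(ii)} \emph{Every $Q$-composition factor of $T$ affords $1$ or $\alpha$. The group $[T,Q]$ is abelian, and $Q$ has no non-trivial fixed points on it.}

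We prove the first assertion by induction, for every $t$-group $T$ acted on by $Q$ such that, with $B=\C_T(Q)$, all the composition factors of $\N_T(B)/B$ afford $\alpha$. A minimal $Q$-invariant subgroup $Z_1$ of $\Z(T)$ normalizes $B$, so it affords $1$ or $\alpha$. It suffices to check the hypothesis for $T/Z_1$, and this is clear if $Z_1\le B$. Otherwise put $N_1=\N_T(B\times Z_1)$, so that $N_1=B[N_1,Q]$. As $Q$ centralizes $BZ_1/Z_1$, so does $[N_1,Q]$. Commutation then gives a $Q$-homomorphism $[N_1,Q]\to\operatorname{Hom}(B,Z_1)$, whose kernel lies in $\N_T(B)$. Hence all the composition factors of $N_1$ afford $1$ or $\alpha$, and those of $N_1/BZ_1$ afford $\alpha$, as wanted.

For $Y=[T,Q]$, all the factors of $Y/Y'$ afford $\alpha$. Those of $Y'/[Y',Y]$ then afford $\alpha^2\notin\{1,\alpha\}$. Thus $Y'=1$, and (ii) follows.

\smallskip
\noindent\textbf{(iii)} \emph{We have $FQ\trianglelefteq H$, the normal closure of $Q$ is $[F,Q]Q$, and $|Z|=t$.}

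Let $X$ be a chief factor of $H$ below $T$. By (i), $H/\C_H(X)=R\langle g\rangle$, where $R$ is a normal $q'$-subgroup and $\langle g\rangle$ is the image of $Q$. We claim that $g$ is central. Choose a $g$-invariant Sylow $s$-subgroup $R_s$ of $R$ for each prime $s$. If $q=3$, a Sylow $2$-subgroup of $H$ normalizes $Q$, so we can choose $R_2$ centralized by $g$. If $g$ centralizes $R_s$ for all $s\ne t$, then $[R,g]=[R_t,g]\le\Oo_t(H/\C_H(X))=1$.

Otherwise there are $s\ne t$ and $y\in R_s$ with $[g,y]\ne1$. Then $K=\langle g,g^y\rangle$ is a non-abelian $\{s,q\}$-group. By (ii), each of $g$ and $g^y$ is diagonalizable on $X$ with at most two eigenvalues. So the algebra they generate is an image of the group algebra of a dihedral group, and the absolutely irreducible constituents of $X_K$ have dimension at most $2$. One of them has dimension $2$, so $s=2$ and $q\ge5$. The projective image of $K$ on this constituent is a non-cyclic solvable $t'$-group, hence dihedral, $A_4$ or $S_4$. None of these is generated by $q$-elements, and the claim is proved.

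It follows that the normal subgroup $J=[H,Q]$ centralizes $\E(H)$ and every chief factor of $H$ below $F$. Then $\F^*(J)$ is hypercentral in $J$, so $J$ is nilpotent and $J\le F$. Hence $FQ\trianglelefteq H$, the normal closure of $Q$ is $[F,Q]Q$, and $H=F\N_H(Q)$. Finally $Z\cap L=\C_Z(Q)$ is normal in $H$, hence trivial, and $|Z|=t$.

\smallskip
We can now choose $L$. Consider a prime $t$ such that, with $T=\Oo_t(H)$, the group $[T,Q]$ is non-cyclic for some $q\in\Delta$. Let $\Delta_t$ be the set of these primes $q$; they all divide $t-1$. The group $D=\Omega_1(\Z_2(T))$ has exponent $t$, and $D/Z$ is an $\mathbb F_t$-space centralized by $F$. For $q\in\Delta_t$, the abelian group $[T,Q]$ contains an elementary abelian normal subgroup of $T$ of order $t^2$, which lies in $D$. So $\C_{D/Z}(Q)$ is a proper subspace by (ii), and by (iii) it is the same for all Sylow $q$-subgroups of $H$. As $|\Delta_t|<t$, there is $x_t\in D$ whose image lies in none of these subspaces.

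The complements of $Z$ in $\langle x_t\rangle\times Z$ are conjugate in $T$, and $\C_V(Z)=0$. Therefore $x_t$ has a non-zero fixed vector in every non-zero $T$-submodule of $V$. Treating the primes $t$ in turn, we see that the elements $x_t$ have a common non-zero fixed vector. Let $L$ be an extremal subgroup containing all of them. If $q$ is as in the statement, then $q\in\Delta$ and $Q$ centralizes $L$, so $q$ lies in no $\Delta_t$. Thus $[F,Q]$ is cyclic, and $q$ is affine by (iii).
\end{proof}

\begin{proposition}\label{orbit}
Let $V$ be an irreducible $\mathbb F_rH$-module, $\ov H=H/\C_H(V)$ and $E=\E(\ov H)$. Let $\pi$ be a set of odd primes, with $3\notin\pi$ unless $H$ is $3$-solvable. There are $0\ne v\in V$ and $\epsilon\in\{0,1\}$, with $\epsilon=0$ if $r\nmid|\ov H|$, such that:
\begin{enumerate}[\upshape(a)]
\item every prime lost at $v$ divides $|E|$ or is affine for $H$;
\item at most $|\pi\cap\pi(E)\cap\pi(n_v)|+\epsilon$ primes of $\pi\cap\pi(E)$ are lost at $v$;
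\item if $H$ is not $3$-solvable, and either $\epsilon=1$ or $r\nmid|\ov H|$, then $3$ is not lost at $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in $\ov H$, as Lemma~\ref{lift} allows. Take $L$ as in Lemma~\ref{fitting}. Let $S_1,\dots,S_k$ represent the conjugacy classes of components. Split $\pi\cap\pi(E)$ into disjoint sets $\pi_i\subseteq\pi(S_i)$; these consist of primes larger than $3$.

In each component $S$ other than the $S_i$, choose an element $x_S$ whose image in $S/\Z(S)$ has order $2$. These elements generate an abelian group $D$, which acts on $\C_V(L)$. Let $D_0$ be the kernel of an irreducible $D$-submodule of $\C_V(L)$. Then $D/D_0$ is cyclic, and $U_0=\C_V(LD_0)$ is a non-zero module for $S_1\cdots S_k$.

Suppose that a non-zero $S_i\cdots S_k$-submodule $U_{i-1}$ has been defined. Take an irreducible $S_i$-submodule $W_i$ of $U_{i-1}$. Choose $w_i\in W_i$ by Lemma~\ref{quasi}, applied to $S_i/\C_{S_i}(W_i)$ and $\pi_i$; if $W_i$ is trivial, take any $w_i\ne0$. Then
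\[
U_i=\{\varphi(w_i)\mid\varphi\in\operatorname{Hom}_{S_i}(W_i,U_{i-1})\}
\]
is a non-zero $S_{i+1}\cdots S_k$-submodule of $U_{i-1}$. Finally, let $0\ne v\in U_k$. For each $i$ we may identify $W_i$ with the $S_i$-submodule generated by $v$, in such a way that $w_i=v$. As $S_i$ is subnormal, $|S_i:(S_i)_v|$ divides $n_v$.

Let $q$ be lost at $v$, with $q\nmid|E|$. Then $Q$ centralizes $E_v$. Suppose that $Q$ has a non-trivial orbit on the components. This orbit has length at least $3$, so it contains two components $S,S^*$ that are not among the $S_i$. Since $D/D_0$ is cyclic, $D_0\cap\langle x_S,x_{S^*}\rangle$ contains an element outside $\Z(E)$. This element is centralized by $Q$, so its support in $E/\Z(E)$ is a non-empty $Q$-invariant subset of $\{S,S^*\}$, which is absurd. Hence $Q$ normalizes every component, and it stabilizes every $W_i$.

Now $Q$ centralizes $S_i$: this is clear if $W_i$ is trivial, and otherwise follows from Lemma~\ref{quasi}(a). The Sylow $q$-subgroups are conjugate within the kernel of the action on the components, so they all centralize $S_i$. Thus $Q$ centralizes $E$, and Lemmas~\ref{fitting} and~\ref{lift} give (a).

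If $q$ is lost at $v$ and divides $|S_i|$, then $Q\cap S_i$ is an abelian Sylow subgroup of $S_i$ which is normal in $(S_i)_v$. So $W_i$ is non-trivial and $q$ is lost at $w_i$. Summing Lemma~\ref{quasi}(b) over $i$ gives (b), where $\epsilon=1$ if its second alternative is used. This can happen only for the index $i$ with $r\in\pi_i$, and then $3$ is not lost at $v$. If $H$ is not $3$-solvable, then $3$ is not affine, so the rest of (c) follows from (a) and Lemma~\ref{quasi}(c).
\end{proof}

\section{The existence of good reductions}

Throughout this section $\pi$ is a set of odd primes in $\rho(G)$, with $3\notin\pi$ unless $G$ is $3$-solvable. The \emph{balance} of a reduction of $G$ is the number of primes of $\pi$ that it gains minus the number of primes of $\pi$ that it loses. A reduction $(X,e)$ with $|X|<|G|$ is \emph{good} if its balance is positive, or if its balance is zero and either $G$ is $3$-solvable or the prime $3$ is not lost.

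\begin{lemma}\label{nonabelian}
Let $M$ be a non-abelian minimal normal subgroup of $G$ which is not simple, or is a Suzuki group. Then $G$ has a good reduction.
\end{lemma}

\begin{proof}
Put $C=\C_G(M)$. We construct a random $\theta\in\Irr(M)$ such that each prime $q\ne3$ dividing $|G/C|$ divides $e_\theta$ with probability at least $1/2$. This suffices. Indeed, $(C,e_\theta)$ can lose only divisors of $|G/C|$, and $3\in\pi^*(e_\theta)$ when $e_\theta$ is even; so the expected balance is non-negative. If no outcome has positive balance, then all have balance zero, and one with $e_\theta$ even is good.

Let $M={}^2B_2(q_0)$. By \cite{Su}, it has an irreducible character of degree $(q_0-1)\sqrt{q_0/2}$, and its characters of degree $q_0^2+1$ are parametrized by the pairs $\{\xi,\xi^{-1}\}$ of non-trivial characters of a cyclic group of order $q_0-1$. If $\xi$ is faithful, no non-trivial field automorphism fixes this pair, so the inertia group is $MC$. We choose each of these two characters with probability $1/2$.

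Now let $M=S_1\times\dots\times S_n$ with $n\ge2$. Identify each simple factor with $S=S_1$ by means of conjugation by a fixed element of $G$, and put $A=\N_G(S)/\C_G(S)$. There are $\varphi_1,\dots,\varphi_4\in\Irr(S)$ of distinct degrees such that every prime in $\pi(A)$ divides some $\varphi_j(1)|A:I_A(\varphi_j)|$. To see this, list the characters $\theta_1,\theta_2$ of Proposition~\ref{simple}, followed by one of degree divisible by the associated prime, if any. Delete those that repeat an earlier degree, and complete the list using the fact that $S$ has at least four degrees \cite[12.15]{Is}.

Colour $\{S_1,\dots,S_n\}$ as in Lemma~\ref{colour}, and then permute the four colours uniformly at random, obtaining $f$. Each colour occurs with probability at least $1/2$. Let $\theta=\varphi_{f(S_1)}\times\dots\times\varphi_{f(S_n)}$. The prime divisors of $|S|$ clearly behave as required. As $I_G(\theta)$ stabilizes $f$, so do the primes $q\ge5$ dividing the order of the permutation group induced by $G$. For any remaining prime $q\ne3$ in $\pi(G/C)$, each Sylow $q$-subgroup of $G$ normalizes all the $S_i$ and induces on each a non-trivial Sylow subgroup of $A$. So $q$ divides $|G:I_G(\theta)|$ whenever the appropriate colour occurs.
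\end{proof}

\begin{lemma}\label{complemented}
If $G=M\rtimes H$, where $M$ is an abelian minimal normal subgroup, then $G$ has a good reduction.
\end{lemma}

\begin{proof}
Let $\Lambda=\pi\setminus\rho(H)$, and let $\Gamma$ be the set of primes in $\pi$ that are affine for $H$. The reduction of $H\cong G/M$ given by Lemma~\ref{affine} is good if $|\Gamma|\ge|\Lambda|$. So assume $|\Lambda|>|\Gamma|$, and apply Proposition~\ref{orbit} to $V=\Irr(M)$. For $s\in\Lambda$, the normal abelian Sylow $s$-subgroup of $H$ acts non-trivially on $V$, because $s\in\rho(G)$. Hence $s$ divides $n_v$. No prime in $\Lambda\cup\Gamma$ divides $|E|$, so $(H_v,n_v)$ has balance at least $|\Lambda|-|\Gamma|-\epsilon\ge1-\epsilon$. It is good by Proposition~\ref{orbit}(c).
\end{proof}

The most delicate case is that of non-abelian normal Sylow subgroups.

\begin{lemma}\label{sylow}
Assume that $G\ne1$ and that every minimal normal subgroup of $G$ is the derived subgroup of a normal Sylow $p$-subgroup, for some $p\in\pi$. Then $G$ has a good reduction.
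\end{lemma}

\begin{proof}
Suppose not. Write $G=P\rtimes H$, where $P$ is a Sylow $p$-subgroup, $p\in\pi$, and $M=P'$ is minimal normal in $G$. Then $M\le\Z(P)$, and $M$ is the only minimal normal subgroup of $G$ inside $P$. Let $\Gamma$ be the set of primes in $\pi$ that are affine for $H$, and put $\Lambda=\pi\setminus(\rho(H)\cup\{p\})$. For $s\in\Lambda$, the normal abelian Sylow $s$-subgroup $A_s$ of $H$ acts non-trivially on $P$.

\smallskip
\noindent\textbf{(i)} \emph{Linear characters of $P$.} The reduction of $H$ in Lemma~\ref{affine} loses only primes in $\Lambda\cup\{p\}$. As it is not good, it gains at most $|\Lambda|$ primes of $\pi$. In particular $|\Gamma|\le|\Lambda|$.

Write $P/\Phi(P)=M_1\times\dots\times M_k$ with each $M_j$ irreducible under $H$. Put $K_j=\prod_{i\ne j}M_i$ and $H_j=K_jH$, so that $G/\Phi(P)=M_j\rtimes H_j$. Apply Proposition~\ref{orbit} to the $H_j$-module $\Irr(M_j)$, obtaining a vector $v_j$ with $\epsilon=0$. Let $\Gamma_j$ be the set of primes in $\pi$ that are lost at $v_j$ and affine for $H_j$. Let $\Lambda_j$ be the set of $s\in\Lambda$ such that $A_s$ acts non-trivially on $M_j$. The reduction (R2) given by $v_j$ has balance at least $|\Lambda_j|-|\Gamma_j|-1$. By Proposition~\ref{orbit}(c) this balance must be negative, so $|\Lambda_j|\le|\Gamma_j|$.

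For $q\in\Gamma_j$, a Sylow $q$-subgroup of $H_j$ is normal in the stabilizer of $v_j$, which contains $K_j$. So the Sylow $q$-subgroups of $H_j$ centralize $K_j$, and hence they all lie in $H$. They act non-trivially on $M_j$. It follows that the $\Gamma_j$ are pairwise disjoint subsets of $\Gamma$. Since $\Lambda=\bigcup\Lambda_j$, we get
\[
|\Gamma|\le|\Lambda|\le\sum_j|\Lambda_j|\le\sum_j|\Gamma_j|\le|\Gamma|.
\]
Thus the $\Lambda_j$ partition $\Lambda$, the $\Gamma_j$ partition $\Gamma$, and $|\Lambda_j|=|\Gamma_j|$ for all $j$. The last assertion of Lemma~\ref{affine} now yields
\begin{equation}\label{tight}
\pi\cap\pi(|H:\C_H(Y_q)|)\subseteq\Gamma\qquad\text{for every }q\in\Gamma.
\end{equation}

\smallskip
\noindent\textbf{(ii)} \emph{Non-linear characters of $P$.} Apply Proposition~\ref{orbit} to the $H$-module $\Irr(M)$, obtaining $\mu\ne1_M$. Some $\theta\in\Irr(P|\mu)$ is $H_\mu$-invariant \cite[13.28]{Is}. It is non-linear and, by coprimality, it extends to its inertia group $PH_\mu$. Hence $(H_\mu,p\,n_\mu)$ is a reduction of $G$. We compose it with the reduction of $H_\mu$ given by Lemma~\ref{affine}.

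Let $\Gamma_0$ be the set of primes of $\Gamma$ lost at $\mu$, and $\Lambda_0$ the set of $s\in\Lambda$ with $[M,A_s]\ne1$. A prime in $\Gamma\setminus\Gamma_0$ lies in $\pi^*(n_\mu)$ or is affine for $H_\mu$, so it is gained. So are $p$ and the primes in $\Lambda_0$. The balance is therefore at least
\[
1+(|\Gamma|-2|\Gamma_0|)+(2|\Lambda_0|-|\Lambda|)=1+2(|\Lambda_0|-|\Gamma_0|).
\]
Hence $|\Gamma_0|>|\Lambda_0|$, and $|\Gamma_0\cap\Gamma_j|>|\Lambda_0\cap\Lambda_j|$ for some $j\geq 1$. As $|\Gamma_j|=|\Lambda_j|$, we can fix $q\in\Gamma_0\cap\Gamma_j$ and $t\in\Lambda_j\setminus\Lambda_0$. By Lemma~\ref{lift}(c), the group $Y=Y_q$ acts faithfully on both $M$ and $M_j$.

\smallskip
\noindent\textbf{(iii)} \emph{The module $V=\Irr(P/\Phi(P))$ is irreducible.} Both $Y$ and $A_t$ centralize $K_j$ and have no non-trivial fixed points on $M_j$. As $P/M$ is abelian and the action is coprime, $\C_{P/M}(A_t)=\C_{P/M}(Y)$. Also, $A_t$ centralizes $M$ while $\C_M(Y)=1$. Thus $\C_P(A_t)=M\times\C_P(Y)$, and this group is abelian. By the three subgroups lemma it centralizes $[P,A_t]$, so it is central in $P$. Then $\C_P(Y)$ is normal in $G$ and meets $M$ trivially. Hence $\C_P(Y)=1$ and $K_j=1$.

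\smallskip
Put $C=\C_H(V)=\C_H(P)$ and $\ov H=H/C$. A prime in $\pi\setminus\{p\}$ that does not divide $|\ov H|$ lies in $\rho(C)$, so it is not lost by any of the reductions below.

\smallskip
\noindent\textbf{(iv)} \emph{We have $\pi\cap\pi(\ov H)=\Lambda\cup\Gamma$.} Let $Q\in\operatorname{Syl}_q(H)$. Since $\C_{\ov Q}(\ov Y)\le\Oo_q(\ov H)=1$, an element that normalizes $\ov Q$ and centralizes $\ov Y$ also centralizes $\ov Q$. Therefore $\C_{\ov H}(\ov Y)=\ov Y\times N$, where $N=\C_{\ov H}(\ov Y\,\ov Q)\trianglelefteq\ov H$.

On each homogeneous component of $V_N$, the group $\ov Y\,\ov Q$ induces a non-abelian group of $N$-automorphisms, because its derived subgroup $\ov Y$ fixes no non-zero vector. So no such component is irreducible, and $V_N$ contains $W\oplus W$ for a faithful $N$-module $W$. A coprime linear group has a base of size at most two \cite[Theorem~1.1]{HP}. Hence $N_u=1$ for some non-zero $u\in V$; also $\ov Y_u=1$.

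By \eqref{tight}, the reduction $(H_u,n_u)$ gains every prime in $\Lambda'=(\pi\cap\pi(\ov H))\setminus\Gamma$. Its balance is thus at least $|\Lambda'|-|\Gamma|-1$. If $G$ is not $3$-solvable, then one of $C$ and $N$ is not, and $3$ is not lost. We conclude that $|\Lambda'|\le|\Gamma|=|\Lambda|$. As $\Lambda\subseteq\Lambda'$, this proves (iv).

\smallskip
\noindent\textbf{(v)} \emph{We have $|M|\ge|V|$.} For any non-zero $u\in V$, the reduction $(H_u,n_u)$ gains $\Lambda$, and the primes of $\pi$ it loses lie in $\Gamma\cup\{p\}$. If $q$ divided $n_u$, its balance would be positive. So each non-zero vector is fixed by one of the $|Y|$ Sylow $q$-subgroups of $\ov H$, and by only one since $\ov Y_u=1$. Writing $|V|=p^n$ and $|\C_V(Q)|=p^m$, we get $|Y|=(p^n-1)/(p^m-1)$. Both $p$ and $|Y|>1$ are odd, so $n\ge3$. By Zsigmondy's theorem, $|Y|$ is divisible by a primitive prime divisor of $p^n-1$. As $Y$ is faithful on $M$, (v) follows.

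\smallskip
To finish, take $x\in P\setminus\Phi(P)$. The homomorphism $P\to M$ given by $y\mapsto[x,y]$ is trivial on $\Phi(P)\langle x\rangle$, so by (v) it is not onto. Choose $\lambda\ne1_M$ in $\Irr(M)$ trivial on its image, and put $R/\ker\lambda=\Z(P/\ker\lambda)$. Then $R>M$.

The product $A$ of the groups $A_s$ with $s\in\Lambda\setminus\Lambda_0$ centralizes $M$ and normalizes $R$, and $\C_{R/M}(A_s)=1$ for each such $s$. By coprime action, if $A\ne1$ then $R/\ker\lambda=M/\ker\lambda\times[R/\ker\lambda,A]$. So $\lambda$ has an extension to $R$ that is fixed by none of these $A_s$. Let $\theta\in\Irr(P)$ lie over this extension. Then $\theta$ is non-linear, and no $A_s$ with $s\in\Lambda$ fixes it: for $s\in\Lambda_0$, already $\lambda$ is moved. The reduction $(C,e_\theta)$ therefore gains $\Lambda\cup\{p\}$, and the primes of $\pi$ it loses lie in $\Gamma$. Its balance is positive, a contradiction.
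\end{proof}

\begin{theorem}\label{reduction}
If $G\ne1$ has no non-abelian simple normal subgroup of order divisible by $3$, then $G$ has a good reduction.
\end{theorem}

\begin{proof}
By Lemmas~\ref{nonabelian} and~\ref{complemented}, we may assume that every minimal normal subgroup $M$ lies in $\Phi(G)$. Then $(G/M,1)$ is good unless there is $p\in\pi\setminus\rho(G/M)$. In that case a Sylow $p$-subgroup $P$ of $G$ is normal by the Frattini argument. It is non-abelian since $p\in\rho(G)$, so $P'=M$. If this happens for every $M$, then Lemma~\ref{sylow} applies.
\end{proof}

\begin{corollary}\label{threesolvable}
If $G$ is $3$-solvable and $\pi\subseteq\rho(G)\setminus\{2\}$, then $2|\pi\cap\pi^*(\chi(1))|\ge|\pi|$ for some $\chi\in\Irr(G)$.
\end{corollary}

\begin{proof}
We may assume $G\neq 1$. Take a good reduction $(X,e)$ and put $\pi_1=(\pi\cap\rho(X))\setminus\pi^*(e)$. At least half of the primes in $\pi\setminus\pi_1$ lie in $\pi^*(e)$. Now apply induction to $X$ and $\pi_1$.
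\end{proof}

\section{The general bound: a proof of Theorems A and B}

\begin{proof}[Proof of Theorems A and B]
Write $\sigma=\sigma(G)$ and $\pi=\rho(G)\setminus\{2,3\}$. Starting from $(G_0,\pi_0)=(G,\pi)$, we construct sections $G_j$ of $G$ and sets $\pi_j\subseteq\pi\cap\rho(G_j)$. As long as $G_j$ is not $3$-solvable, we perform one of the following steps.

\begin{enumerate}[(I)]
\item If $G_j$ has a non-abelian simple normal subgroup $S$ of order divisible by $3$, put $G_{j+1}=\C_{G_j}(S)$, $\tau=\pi_j\cap\pi(G_j/G_{j+1})$ and $\pi_{j+1}=\pi_j\setminus\tau$.
\item Otherwise take a reduction $(G_{j+1},e)$ of $G_j$ which is good for $\pi_j$, and put $\pi_{j+1}=(\pi_j\cap\rho(G_{j+1}))\setminus\pi(e)$.
\end{enumerate}

The process ends with a $3$-solvable group $G_m$. Let $d$ be the product of the integers $e$ in the steps of type (II), let $B\ge0$ be the sum of their balances, and let $\omega$ be the set of primes removed in these steps. Then
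\[
2|\omega\cap\pi(d)|\ge|\omega|+B.
\]
Let $(S_1,\tau_1),\dots,(S_k,\tau_k)$ come from the steps of type (I). The set $\pi$ is the disjoint union of $\omega,\pi_m,\tau_1,\dots,\tau_k$. By Corollary~\ref{threesolvable}, there is $\psi\in\Irr(G_m)$ whose degree is divisible by at least half of the primes in $\pi_m$.

\smallskip
Suppose first that $k=0$, so that $(G_m,d)$ is a reduction of $G$. We show that $2\sigma\ge|\rho(G)|-1$. Considering $d\psi(1)$, we get $2\sigma\ge|\pi|+B$, and even $2\sigma\ge|\pi|+2$ if $\gcd(d,6)>1$. So we may assume $3\in\rho(G)$, $B=0$ and $\gcd(d,6)=1$. Then $3\in\rho(G_m)$, by the definition of a good reduction. Applying Corollary~\ref{threesolvable} to $\pi_m\cup\{3\}$ instead, we obtain $2\sigma\ge|\pi|+1$, as required.

\smallskip
Now let $k\ge1$, so that $|\rho(G)|=|\pi|+2$. Apply Proposition~\ref{simple} to the almost-simple group $G_j/G_{j+1}$ with socle $S_i$. Put $\alpha_i=\pi(e_{\theta_1})$ and $\beta_i=\pi(e_{\theta_2})$, computed in $G_j$, and let $\gamma_i$ consist of the associated prime of $S_i$, if there is one. These three sets together cover $\tau_i\cup\pi(S_i)$. By (R1) and composition of reductions, for any choice of $X_i\in\{\alpha_i,\beta_i,\gamma_i\}$ we have
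\begin{equation}\label{choice}
|\pi(d\psi(1))\cup X_1\cup\dots\cup X_k|\le\sigma.
\end{equation}
Take two such choices $(X_i)$ and $(X_i')$, and put
\[
c=\sum_i|\tau_i\setminus(X_i\cup X_i')|,\qquad
u=\Bigl|\{2,3\}\cap\bigcup_iX_i\Bigr|+\Bigl|\{2,3\}\cap\bigcup_iX_i'\Bigr|.
\]
Adding the two instances of \eqref{choice} gives $2\sigma\ge|\pi|-c+u$, that is,
\begin{equation}\label{sum}
|\rho(G)|\le2\sigma+2+c-u.
\end{equation}

Call the index $i$ \emph{essential} if no two of $\alpha_i,\beta_i,\gamma_i$ cover $\tau_i$, and let $n$ be the number of essential indices. For such an index, all three sets meet $\tau_i$. In particular the associated prime $p_i$ lies in $\tau_i$, so $p_i\ge5$ and $\{2,3\}\subseteq\alpha_i\cup\beta_i$.

If $n=0$, take $(X_1,X_1')=(\alpha_1,\beta_1)$, and for $i>1$ take two sets covering $\tau_i$. As $\alpha_1\cup\beta_1$ misses at most one prime of $\tau_1\cup\{2,3\}$, we have $u-c\ge1$.

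If $n\ge1$, take $\{X_i,X_i'\}=\{\alpha_i,\beta_i\}$ for the essential indices, and two sets covering $\tau_i$ for the others. Then $c=n$ and $u\ge2$. If $n\ge2$, we can order the pairs so that $2$ occurs in both choices, and then $u\ge3$. If $n\ge3$, we can achieve $u=4$. Indeed, for an essential index, either one of $\alpha_i,\beta_i$ contains $\{2,3\}$, or one contains $2$ and the other contains $3$. Two essential indices are of the same kind, and we order their pairs in opposite ways.

In all cases, including $k=0$ (where we set $n=0$), we have shown that
\begin{equation}\label{final}
|\rho(G)|\le2\sigma+\max\{1,n-2\}.
\end{equation}
For essential $i$, the group $S_i$ is of Lie type in characteristic $p_i\ge5$, or it is $J_1$ and $p_i=11$. So it has $\PSL_2(p_i)$ as a section. The $p_i$ are distinct, whence $n\le\nu(G)$ and Theorem~B follows.

If $n\ge2$, choose in \eqref{choice} a set containing $2$ for one essential index and a set containing $3$ for another. The union contains $2$, $3$ and a prime of $\tau_i$ for every essential $i$. Hence $\sigma\ge n+2$. Now \eqref{final} gives $|\rho(G)|\le\max\{2\sigma+1,3\sigma-4\}$, which is Theorem~A.
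\end{proof}

\begin{remark}\label{equality}
If $\sigma=\sigma(G)\ge6$ and $|\rho(G)|=3\sigma-4$, then $G$ has $\sigma-2$ pairwise non-isomorphic non-abelian simple sections, each of order divisible by at most five primes. In fact, the proof gives $n=\sigma-2\ge4$. Let $i$ be essential, and suppose that one of $\alpha_i,\beta_i,\gamma_i$ contains, besides a prime of $\tau_i$, another prime $z\ge5$. Use this set in \eqref{choice}. Two other essential indices $j$ with $z\notin\tau_j$ can supply $2$ and $3$, while every essential index $j$ supplies a prime of $\tau_j\setminus\{z\}$. This gives $\sigma\ge n+3$, a contradiction. So $|\pi(S_i)|\le5$.
\end{remark}

\section{The coefficient 3: a proof of Theorem C}

We need many primes $p$ such that $p-1$ and $p+1$ both have a large prime factor. The method of M. Goldfeld \cite{Go} gives a prime factor beyond the square root for asymptotically at least half of the primes, for each sign separately. An upper bound sieve raises this proportion strictly above one half.

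\begin{lemma}\label{primes}
There are $\delta,c>0$ such that, for all large $x$, at least $cx/\log x$ primes $p\le x$ have the property that each of $p-1$ and $p+1$ has a prime divisor larger than $x^{1/2+\delta}$.
\end{lemma}

\begin{proof}
Fix $a\in\{1,-1\}$ and $0<\delta<\eta\le1/10$. Let $P(m)$ be the number of primes $p\le x$ with $m\mid p+a$. With $r$ running over the primes,
\[
\sum_r\sum_{k\ge1}P(r^k)\log r=\sum_{p\le x}\log(p+a)=(1+o(1))x.
\]
The terms with $k\ge2$ contribute $o(x)$: use the Brun--Titchmarsh inequality $P(m)\le2x/(\varphi(m)\log(x/m))$ for $m=r^k\le x^{1/2}$, and $P(m)\le(x+1)/m$ otherwise. Among the terms with $k=1$, those with $r\le x^{1/2-\delta}$ contribute $(\frac12-\delta+o(1))x$, by the Bombieri--Vinogradov theorem. Those with $x^{1/2-\delta}<r\le x^{1/2+\delta}$ contribute at most $(10\delta+o(1))x$, by Brun--Titchmarsh. Hence
\[
\sum_{r>x^{1/2+\delta}}P(r)\log r\ge(\tfrac12-9\delta-o(1))x.
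\]

For $m\le2x^\eta$, the number of primes $p\le x$ such that $(p+a)/m$ is a prime is $O(x/(\varphi(m)\log^2x))$, uniformly in $m$ \cite[Theorem~3.12]{HR}. Summing over $m$, we find an absolute constant $K$ such that, for large $x$, at most $K\eta x/\log x$ of the numbers $p+a$ have a prime divisor larger than $x^{1-\eta}$.

Let $N_a$ be the number of primes $p\le x$ such that $p+a$ has a prime divisor larger than $x^{1/2+\delta}$. This divisor is unique, so
\[
(\tfrac12-9\delta-o(1))x\le(1-\eta)N_a\log x+K\eta^2x.
\]
Choose $\eta<1/(4K)$ and $\delta<\eta/36$. Then $\liminf_{x\to\infty} N_a(\log x)/x>1/2$ for both values of $a$, and the lemma follows from the prime number theorem.
\end{proof}

\begin{proof}[Proof of Theorem C]
Put $x=s^2$. To each prime $p$ counted in Lemma~\ref{primes}, attach the triple consisting of $p$ and the prime divisors of $p-1$ and $p+1$ that exceed $x^{1/2+\delta}$. We discard the $o(x/\log x)$ triples with $p\le x^{1/2+\delta}$. A given prime lies in at most $3x^{1/2-\delta}$ of the remaining triples. A greedy choice therefore yields, for large $s$, at least $x^{1/2}=s$ pairwise disjoint triples.

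Let $y=\lfloor2x^{1/2-\delta}\rfloor$ and $n=s-y$. Take $n$ of these triples, attached to $p_1,\dots,p_n$, and set
\[
G=\PSL_2(p_1)\times\dots\times\PSL_2(p_n).
\]
Every irreducible character degree of $\PSL_2(p_i)$ divides one of $p_i-1$, $p_i$, $p_i+1$, so it has at most one prime divisor larger than $y$. Thus $\sigma(G)\le n+y=s$. On the other hand,
\[
|\rho(G)|\ge3n\ge3s-6s^{1-2\delta}\ge3s-s^{1-\delta}
\]
for all large $s$.
\end{proof}

\end{document}
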